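\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROB}[THM]{Problem}
\newtheorem{CLAIM}{Claim}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newenvironment{clproof}{\begin{list}{}{\setlength{\leftmargin}{5mm}}
\item {\it Proof.} }{\hfill$\lozenge$\end{list}\medskip}

\begin{document}
\title[Hadwiger's conjecture up to a bounded number of forests]
{Hadwiger's conjecture holds up to\\ a bounded number of forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Edwards, Kang, Kim, Oum and Seymour (2015) showed that $t$ colours suffice for $K_{t+1}$-minor-free graphs if each colour class may have maximum degree bounded by a function of $t$. Hadwiger's conjecture, which asks for maximum degree $0$, is now known to be false, and Gu and Xu (2026) conjectured that an absolute constant suffices. We prove this statement with degeneracy in place of maximum degree, and with almost half of the colours to spare: for each $\eps>0$ there exists $d$ such that every $K_{t+1}$-minor-free graph has a vertex partition into $\ceil{(\frac12+\eps)t}$ induced $d$-degenerate subgraphs. In particular, the colouring predicted by Hadwiger exists after deleting the edges of a bounded number of forests. We also prove that graphs with connectivity a large multiple of $t$ have such a partition with components of bounded size. For these graphs, this confirms the conjecture of Gu and Xu and a stronger conjecture of Morin.
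\end{abstract}
\maketitle

\section{Introduction}

Consider a colouring of the vertices of a graph, not necessarily proper. It has \emph{clustering} $c$ if each monochromatic component has at most $c$ vertices, and \emph{defect} $d$ if each monochromatic component has maximum degree at most $d$. It has \emph{degeneracy} $d$ if each colour class induces a $d$-degenerate graph; that is, every non-empty monochromatic subgraph has a vertex of degree at most $d$. Clustering $d+1$ implies defect $d$, which implies degeneracy $d$. For $d=0$, all three conditions say that the colouring is proper. This paper studies such colourings of $K_{t+1}$-minor-free graphs. The aim is to use at most $t$ colours, with an error that does not depend on $t$.

Hadwiger~\cite{Hadwiger} conjectured that every $K_{t+1}$-minor-free graph is properly $t$-colourable. This was recently disproved by OpenAI~\cite{OpenAI1}, and Ryan showed that $(\frac32-o(1))t$ colours may be needed (see~\cite{Wood}). So it matters how close to proper a $t$-colouring can be. Edwards, Kang, Kim, Oum and Seymour~\cite{EKKOS} obtained defect $O(t^2\log t)$. Ossona de Mendez, Oum and Wood~\cite{OOW} extended their theorem to list colourings and to classes defined by an excluded subgraph. The defect was reduced to $t-1$ by van den Heuvel and Wood~\cite{vdHW}, and to $(1+o(1))\log t/\log\log t$ by Gu and Xu~\cite{GX}. Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW} obtained clustering bounded by a function of $t$. For degeneracy, a greedy colouring gives $O(\sqrt{\log t})$, since $K_{t+1}$-minor-free graphs have average degree $O(t\sqrt{\log t})$ by the theorem of Kostochka~\cite{Kostochka} and Thomason~\cite{Thomason}.

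All these bounds grow with $t$. Gu and Xu~\cite[Conjecture~1.1]{GX} conjectured that $t$ colours suffice with defect bounded by an absolute constant, and Morin conjectured the same for clustering (see~\cite[Conjecture~C]{Wood}). To our knowledge, every previous result with constant error uses at least about $2t$ colours. Norin~\cite{Norin} found a proper $(3t-2)$-colouring, and Wood~\cite{Wood} adapted his proof to find a $(2t-1)$-colouring with clustering $2$.

Our main result achieves constant degeneracy with far fewer than $t$ colours.

\begin{THM}\label{main}
For every $\eps>0$ there is an integer $d$ such that for every $t\geq1$, every $K_{t+1}$-minor-free graph has a $\ceil{(\frac12+\eps)t}$-colouring with degeneracy $d$.
\end{THM}

A $d$-degenerate graph is the union of $d$ forests, so the case $\eps=\frac12$ gives the statement in the title.

\begin{COR}\label{forests}
There is an integer $d$ such that for every $t\geq1$, every $K_{t+1}$-minor-free graph contains $d$ forests, the deletion of whose edges leaves a properly $t$-colourable graph.
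\end{COR}

We deduce Theorem~\ref{main} from a stronger conclusion for highly connected graphs.

\begin{THM}\label{connected}
For every $\eps>0$ there are integers $C$ and $c$ such that for every $t\geq1$, every $Ct$-connected $K_{t+1}$-minor-free graph has a $\ceil{(\frac12+\eps)t}$-colouring with clustering $c$.
\end{THM}

Thus the conjectures of Morin and of Gu and Xu hold for $Ct$-connected graphs. We do not prove these conjectures in general, since the colour classes in Theorem~\ref{main} may contain vertices of large degree.

The factor $\frac12$ has the following source. The methods of Duchet and Meyniel~\cite{DM}, Reed and Seymour~\cite{RS} and Norin~\cite{Norin} obtain at most one branch set of a complete minor from each colour class. However, two disjoint independent sets are joined by an edge whenever each has more than half the maximum weight of an independent set. (The simplest instance of this fact underlies the `seagulls' of Chudnovsky and Seymour~\cite{CS}.) So each class of an optimal colouring should provide nearly two branch sets. We make this precise by linear programming. The resulting sets are not connected, but we arrange that they consist of $O(t)$ connected pieces in total, which high connectivity allows us to join.

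The rest of the paper runs as follows. Section~\ref{Families} proves the halving statement just described, and Section~\ref{Chordal} constructs the connected pieces. Together these colour all but a small fraction of any given weight. Section~\ref{Small} gives the tool that handles the uncoloured vertices, and Section~\ref{Linking} shows how to join the pieces. Theorems~\ref{connected} and~\ref{main} are proved in Sections~\ref{High} and~\ref{MainProof}. Section~\ref{Applications} gives two applications and discusses lower bounds.

Graphs are finite and simple, and a $k$-connected graph has more than $k$ vertices. A vertex set is \emph{connected} if it is non-empty and induces a connected subgraph. Two disjoint vertex sets \emph{touch} if an edge joins them. The \emph{touching graph} of a family of disjoint sets has these sets as its vertices and the touching pairs as its edges. A \emph{$K_s$-model} is a family of $s$ disjoint, pairwise touching, connected sets. Let $N(X)$ be the set of vertices outside $X$ with a neighbour in $X$. Weights are non-negative, and $w(X):=\sum_{v\in X}w(v)$.

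\section{Complete Families}\label{Families}

A \emph{complete family} in a graph is a collection of disjoint, pairwise touching vertex sets, which need not be connected. The largest size of such a family is known as the pseudoachromatic number. This section shows that, after deleting few vertices, the chromatic number is at most about half of this number.

Let $y$ assign a non-negative real $y_I$ to each non-empty subset $I$ of a finite set $V$. The \emph{mass} of $y$ is $|y|:=\sum_Iy_I$, the \emph{load} of $v\in V$ is $\sum_{I\ni v}y_I$, and the \emph{codegree} of $y$ is the maximum of $\sum_{I\ni u,v}y_I$ over distinct $u,v\in V$. Call $y$ a \emph{fractional matching} if all loads are at most $1$, and a \emph{fractional cover} if all loads are at least $1$. We need the fractional form of the Frankl--R\"odl--Pippenger theorem.

\begin{THM}[Kahn~\cite{Kahn}]\label{nibble}
For all $r\in\mathbb N$ and $\eta>0$ there exists $\kappa>0$ such that the following holds whenever $y$ has codegree at most $\kappa$ and is supported on sets of size at most $r$.
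\begin{enumerate}[(i)]
\item If $y$ is a fractional matching, then its support contains at least $(1-\eta)|y|$ disjoint sets.
\item If $y$ is a fractional cover, then $V$ is covered by at most $(1+\eta)|y|$ sets in its support.
\end{enumerate}
\end{THM}

We first extend (i) so that the matching nearly avoids a given sparse graph.

\begin{LEM}\label{avoid}
For all $r,D\in\mathbb N$ and $\eta>0$ there exists $\kappa>0$ with the following property. Let $\Gamma$ be a graph with maximum degree at most $D$ on a set $V$ of $n$ vertices. Let $y$ be a fractional matching on $V$ with codegree at most $\kappa$, supported on sets of size at most $r$. Then the support of $y$ contains at least $|y|-\eta n$ disjoint sets, each independent in $\Gamma$, such that the edges of $\Gamma$ between any two of them are covered by one vertex.
\end{LEM}

\begin{proof}
Let $B:=\ceil{4D/\eta}$, and let $\kappa$ be sufficiently small. Put each vertex independently and uniformly at random into one of $B$ blocks $V_1,\dots,V_B$. Let $y'_I:=B^{|I|-1}y_I$ if $I$ lies in one block, and $y'_I:=0$ otherwise. Then $\mathbb E\,y'_I=y_I$.

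Call $I$ \emph{isolated} if $I$ lies in one block and no vertex of $I$ has a $\Gamma$-neighbour in that block. The expected $y'$-mass of the sets that are not isolated is at most
\[
\kappa|E(\Gamma)|+\sum_Iy_I|I|D/B\leq(\kappa D+\eta/4)n .
\]
If $I\cap I'=\{v\}$, then $y'_I$ and $y'_{I'}$ are independent. Hence the $y'$-load of $v$ has mean at most $1$ and variance at most
\[
B^{2r}\sum_{I\ni v}y_I\sum_{u\in I\setminus\{v\}}\ \sum_{I'\ni u,v}y_{I'}\leq B^{2r}r\kappa .
\]
So its expected excess over $1$ is at most $B^r\sqrt{r\kappa}$. Discard the sets that are not isolated, and decrease $y'$ to remove each excess. For some outcome, this leaves a fractional matching $y''$ on isolated sets, with mass at least $|y|-\eta n/2$ and codegree at most $B^r\kappa$.

Now choose sets in $V_1,\dots,V_B$ in turn. Call a pair of distinct vertices in $V_j$ \emph{bad} if both have a $\Gamma$-neighbour in the same set chosen in an earlier block. Each vertex is in at most $rD^2$ bad pairs. So the subsets of $V_j$ containing a bad pair have $y''$-mass at most $rD^2B^r\kappa|V_j|\leq\eta|V_j|/4$. Discard them, and apply Theorem~\ref{nibble}(i) with $\eta/4$ to the remaining subsets of $V_j$, whose mass is at most $|V_j|$. In total we choose at least $|y|-\eta n$ sets.

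No edge of $\Gamma$ has both ends in chosen sets of the same block. Given chosen sets in different blocks, at most one vertex of the later set has a $\Gamma$-neighbour in the earlier set.
\end{proof}

In the next lemma it is essential that $L$ does not depend on $K$.

\begin{LEM}\label{halving}
For every $\eps\in(0,\frac12]$ there exists $L$ such that the following holds for every $K\geq1$ and every sufficiently large $t$. Let $P$ be a graph with at most $Kt$ vertices and no complete family of size $t+1$. Then deleting some set of at most $Lt$ vertices from $P$ leaves a graph with chromatic number at most $(\frac12+\eps)t$.
\end{LEM}

\begin{proof}
Let $\lambda:=\eps/20$, $\eta:=\lambda^2$, $L:=3/\lambda^2$, $r:=\ceil{4K/\eta}$ and $n:=|V(P)|$. Note that $n/r\leq\eta t/4$.

For $\kappa>0$, let $f(\kappa)$ be the minimum of $|y|+\lambda\sum_vz_v$, where $y$ is supported on independent sets of $P$ and has codegree at most $\kappa$, and where $z_v\geq0$ and $z_v+\sum_{I\ni v}y_I\geq1$ for each vertex $v$. Subsets of independent sets are independent, so some optimal solution satisfies the last constraints with equality. By linear programming duality, $f(\kappa)$ is the maximum of $w(V(P))-\kappa\sum_e\pi_e$, taken over weights $w$ on vertices and weights $\pi$ on pairs of vertices such that
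\begin{equation}\label{dual}
w(v)\leq\lambda\ \text{ for each vertex }v,\qquad w(I)\leq1+\pi(I)\ \text{ for each independent set }I .
\end{equation}
Here $\pi(I)$ is the sum of $\pi_e$ over the pairs $e\subseteq I$.

We first show that $f(\kappa)\leq3t$ for each fixed $\kappa$ and large $t$. Let $m:=\ceil{1/\kappa}$. By averaging, it suffices to find $m$ partitions of $V(P)$, each into at most $3t$ independent sets of size at most $r$, such that no two vertices are in a common class twice. Suppose that some of these partitions have been found. Let $\Gamma_0$ consist of the pairs already in a common class, so $\Gamma_0$ has maximum degree at most $mr$. Call a class \emph{small} if it has at most $r/2$ vertices. Start with singletons, and repeatedly merge two small classes that do not touch in $P\cup\Gamma_0$. At the end, at most $2n/r\leq t/2$ classes are not small.

Let $F$ be the graph on the small classes in which two classes are adjacent if they do not touch in $P$. Such classes touch in $\Gamma_0$, so $F$ has maximum degree at most $mr^2$. Greedily pair up small classes that have no common neighbour in $F$. This leaves at most $m^2r^4+1$ of them unpaired. The union of each pair touches every other small class in $P$. Hence these unions form a complete family, and there are at most $t$ pairs. So there are at most $t/2+2t+m^2r^4+1\leq3t$ classes, as required.

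Fix constants $1=\kappa_0>\kappa_1>\dots>\kappa_{\ceil{3/\eta}}$, each sufficiently small in terms of $\eps$, $K$ and its predecessor. For large $t$, all the values $f(\kappa_i)$ lie in $[0,3t]$. So there are consecutive terms $\kappa>\kappa'$ with $f(\kappa')\leq f(\kappa)+\eta t$. Let $(w,\pi)$ be an optimal dual solution for $\kappa$, and let $(y,z)$ be an optimal solution for $\kappa'$ with equality as above. Since $f(\kappa)\geq0$, we have $\sum_e\pi_e\leq n/\kappa$. Thus $\sum_Iy_I\pi(I)\leq\kappa'n/\kappa\leq\eta t$. Also
\[
\sum_Iy_Iw(I)=\sum_vw(v)(1-z_v)\geq f(\kappa)-\lambda\sum_vz_v\geq|y|-\eta t .
\]
Hence $\sum_Iy_I(1+\pi(I)-w(I))\leq2\eta t$. Each term is non-negative by \eqref{dual}. So the sets $I$ with $w(I)<1-\lambda$ have mass at most $2\lambda t$.

For each other set $I$, divide a circle of length $w(I)$ into arcs, one of length $w(v)$ for each $v\in I$. Choose a uniformly random arc of length $\frac12+\lambda$, and let $S_I$ be the set of vertices whose arcs meet it. Then $w(S_I)\geq\frac12+\lambda$, and each $v\in I$ lies in $S_I$ with probability at most $\rho:=(\frac12+2\lambda)/(1-\lambda)$. Therefore
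\[
y'_S:=\rho^{-1}\sum_{I:\,w(I)\geq1-\lambda}y_I\,\mathbb P(S_I=S)
\]
defines a fractional matching with mass at least $(|y|-2\lambda t)/\rho$ and codegree at most $2\kappa'$. It is supported on independent sets with weight at least $\frac12+\lambda$.

Let $\Gamma$ consist of the pairs $e$ with $\pi_e\geq\lambda/(2r^2)$. Then $|E(\Gamma)|\leq2r^2n/(\lambda\kappa)$. So at most $\eta t$ vertices have $\Gamma$-degree greater than $D:=\ceil{4r^2K/(\lambda\kappa\eta)}$. Discard these vertices, the sets containing them, and the sets of size greater than $r$. This decreases $|y'|$ by at most $\eta t+n/r\leq2\eta t$. Since $D$ does not depend on $\kappa'$, Lemma~\ref{avoid} applies with $\eta/K$ in place of $\eta$. It gives a family $\mathcal M$ of at least $(|y|-2\lambda t)/\rho-3\eta t$ disjoint sets.

Suppose that two members $S,S'$ of $\mathcal M$ do not touch in $P$. Delete at most one vertex from $S\cup S'$ to obtain a set $I$ that is independent in both $P$ and $\Gamma$. Then $w(I)\geq1+\lambda$. But $|I|\leq2r$, so $\pi(I)<\lambda$, which contradicts \eqref{dual}. Thus $\mathcal M$ is a complete family, $|\mathcal M|\leq t$, and
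\[
|y|\leq\rho(1+3\eta)t+2\lambda t\leq(\tfrac12+5\lambda)t .
\]

Finally, delete from $P$ the vertices $v$ with $z_v>\lambda$. There are at most $Lt$ of them, since $\lambda\sum_vz_v\leq3t$. Restrict each set $I$ in the support of $y$ to the remaining vertices, and split it into at most $1+|I|/r$ sets of size at most $r$. This increases the mass by at most $n/r\leq\lambda t$. Dividing by $1-\lambda$ gives a fractional cover with codegree at most $2\kappa'$. By Theorem~\ref{nibble}(ii), the remaining vertices are covered by at most $\frac{1+\lambda}{1-\lambda}(\frac12+6\lambda)t\leq(\frac12+\eps)t$ independent sets.
\end{proof}

\section{Chordal Partitions}\label{Chordal}

A partition of $V(G)$ into connected sets is \emph{chordal} if its parts can be ordered so that, for each part, the earlier parts touching it pairwise touch. In this case, every subfamily of parts that includes no $K_\theta$-model has a properly $\theta$-colourable touching graph, by the greedy algorithm.

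Fix an integer $k\geq2$ and vertex weights $w$, each at most $1/k$. A set $A$ is \emph{thin} if there exists $R\subseteq A$ with $w(R)\leq\frac3kw(A)$ such that each component of $G[A\setminus R]$ has at most $k^2$ vertices. An \emph{atom} is a connected thin set with weight in $[1,2]$.

The next proof follows Reed and Seymour~\cite{RS}, except that it considers $k$ parts at a time rather than two. Minimal connected sets are used in related ways in~\cite{vdHW,Norin,Wood}.

\begin{LEM}\label{atoms}
Every graph $G$ with such weights has a chordal partition in which each part is thin, and each part with weight at least $1$ contains an atom.
\end{LEM}

\begin{proof}
We add the vertices to parts, one connected \emph{piece} at a time. We maintain the invariant that for each component $U$ of the graph of unused vertices, the parts touching $U$ pairwise touch. Call a vertex $x$ of a connected set $S$ \emph{removable} if $S\setminus\{x\}$ is connected or empty.

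Given such a component $U$, let $T\subseteq U$ be a minimal connected set that touches every part touching $U$. If $T$ has fewer than $k$ removable vertices, then let the piece $S:=T$ be a new part. Otherwise, choose $k$ removable vertices of $T$, and let the piece $S$ be a minimal connected subset of $T$ containing them. Let $x$ be the lightest of these $k$ vertices, and call $x$ the \emph{joint} of $S$. So $w(x)\leq w(S)/k$. By the minimality of $T$, there is a part $A$ such that $x$ is the only vertex of $T$ with a neighbour in $A$. Add $S$ to $A$.

The invariant is preserved in both cases. No step makes two existing parts touch for the first time, since the parts touching $U$ already pairwise touch. So the order of creation shows that the final partition is chordal.

Each piece $S$ has at most $k$ removable vertices. Thus each spanning tree of $G[S]$ has at most $k$ leaves, and each layer of a breadth-first search of $G[S]$ has at most $k$ vertices. Fix such layers in every piece. Each edge between two pieces of the same part is incident with a joint. Given a subset $A'$ of a part, group its vertices by layer number modulo $k$, and delete the lightest group and all joints. Each remaining component lies in fewer than $k$ layers of one piece, and so has at most $k^2$ vertices. Hence $A'$ is thin if its joints have total weight at most $2w(A')/k$. In particular, each part is thin.

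Now consider a part with weight at least $1$. List its vertices piece by piece, starting each piece at its joint (if it has one), so that every initial segment is connected. Let $A'$ be the shortest initial segment with $w(A')\geq1$. Then $w(A')\leq2$. The joints in $A'$ have weight at most $w(A')/k+1/k\leq2w(A')/k$, where the term $1/k$ accounts for the last piece. So $A'$ is an atom.
\end{proof}

\section{Sets of Small Weight}\label{Small}

The following lemma turns a fractional packing of subgraphs with large chromatic number into an integral one. It is the combinatorial step in the theorem of Kalton and Roberts~\cite{KR} on submeasures, applied to the chromatic number. The proof is theirs.

\begin{LEM}\label{packing}
Let $n,\sigma\in\mathbb N$ and $q:=1/(20n^2)$. Let $\mathcal R$ be a family of vertex sets in a graph $H$, each inducing a subgraph with chromatic number greater than $3\sigma$. Suppose that for all vertex weights $w$, some $R\in\mathcal R$ has $w(R)\leq q\,w(V(H))$. Then $H$ has $n$ disjoint subgraphs, each with chromatic number greater than $\sigma$.
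\end{LEM}

\begin{proof}
By the minimax theorem, there are $R_1,\dots,R_m\in\mathcal R$, not necessarily distinct, such that each vertex is in at most $qm$ of them. We may assume that $n$ divides $m$. Give each index $i$ three independent uniformly random labels from $\{1,\dots,m/n\}$. The probability that some set of $s\leq qm$ indices receives fewer than $s$ distinct labels is at most
\[
\sum_{1\leq s\leq qm}\binom ms\binom{m/n}s\Big(\frac{sn}m\Big)^{3s}\leq\sum_{s\geq1}(e^2n^2q)^s<1 .
\]
Fix labels for which this does not happen. By Hall's theorem, for each vertex $v$ there is an injection $f_v$ that maps each index $i$ with $v\in R_i$ to one of its labels. Let $R_{i,j}:=\{v\in R_i:f_v(i)=j\}$. Each $R_i$ is the union of at most three of these sets, so $\chi(H[R_{i,j}])>\sigma$ for some label $j$. Some label $j$ has this property for at least $n$ indices $i$. The corresponding sets $R_{i,j}$ are disjoint, since each $f_v$ is injective.
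\end{proof}

\section{Linking}\label{Linking}

This section shows that a sparse random reserve of vertices turns complete families into complete minors. We use four known results. A graph is \emph{$\ell$-linked} if it has at least $2\ell$ vertices, and any collection of at most $\ell$ disjoint pairs of vertices can be joined by disjoint paths.

\begin{THM}[Thomas and Wollan~\cite{TW}]\label{linked}
Every $10\ell$-connected graph is $\ell$-linked.
\end{THM}

\begin{THM}[Delcourt and Postle~\cite{DP}]\label{hub}
There is an integer $b\geq1$ such that for all large $t$ and all $m>t$, every $K_{t+1}$-minor-free graph with average degree at least $bm$ has an $m$-connected subgraph with at most $t^2$ vertices.
\end{THM}

In fact, they prove a bound of the form $t(\log t)^{O(1)}$.

\begin{THM}[Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn~\cite{CGGHK}]\label{sampling}
There is a constant $\alpha$ with the following property. Retain each vertex of an $m$-connected $n$-vertex graph independently with probability $p\geq\alpha\sqrt{(\log n)/m}$. Then with probability at least $1-\exp(-mp^2/\alpha)$, the retained vertices induce a graph with connectivity at least $mp^2/\alpha$.
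\end{THM}

\begin{THM}[Kratsch and Wahlstr\"om~\cite{KW}]\label{cuts}
For every graph $G$ and $X\subseteq V(G)$, there is a set $Z\supseteq X$ of $O(|X|^3)$ vertices such that for all disjoint $S,T,R\subseteq X$, some minimum set of vertices meeting every $S$--$T$ path in $G-R$ is contained in $Z$.
\end{THM}

Given $t$, a set $W\subseteq V(G)$ is \emph{$\ell$-tame} if for every family $\mathcal A$ of at most $\ell$ disjoint connected subsets of $W$, the touching graph of $\mathcal A$ has no complete family of size $t+1$.

\begin{LEM}\label{tame}
For all $p\in(0,1)$ and $\beta,\gamma\in\mathbb N$, there exists $C$ such that the following holds for all large $t$. Let $G$ be a $Ct$-connected $K_{t+1}$-minor-free graph, and let $Y$ be a set of at most $t^\beta$ vertices. Obtain $W$ from $Y$ by deleting each vertex independently with probability $p$. Then $W$ is $\gamma t$-tame with probability at least $\frac9{10}$.
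\end{LEM}

\begin{proof}
Let $\ell:=\gamma t$, $m:=\mu t$ and $C:=b\mu$, where the integer $\mu$ is large in terms of $p$ and $\gamma$. By Theorem~\ref{hub}, $G$ has an $m$-connected subgraph $H$ with at most $t^2$ vertices. Let $Z$ be given by Theorem~\ref{cuts} for $X:=Y\cup V(H)$. Let $G'$ be the graph on $Z$ in which two vertices are adjacent if some path of $G$ joins them and has no internal vertex in $Z$. Since $G$ is $m$-connected and $|Z|>m$, the graph $G'$ is $m$-connected.

Let $\Lambda$ contain each vertex of $Z$ independently with probability $p$. We may take $W=Y\setminus\Lambda$. Let $Q:=V(H)\cap\Lambda$. Since $|Z|$ is polynomial in $t$, Theorem~\ref{sampling} and Chernoff's inequality show that with probability $1-o(1)$, both $G'[\Lambda]$ and $H[Q]$ are $11\ell$-connected, and each vertex of $G'$ has at least $\ell$ neighbours in $\Lambda$. We show that $W$ is then $\ell$-tame.

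Suppose that $\mathcal A$ consists of at most $\ell$ disjoint connected subsets of $W$, and that $\mathcal A_1,\dots,\mathcal A_{t+1}$ is a complete family in its touching graph. Let $T$ consist of one vertex from each member of $\mathcal A$. We claim that $G-(W\setminus T)$ has $|T|$ disjoint $T$--$Q$ paths. If not, then by Menger's theorem and the choice of $Z$, some set $F\subseteq Z$ with $|F|<|T|$ meets all such paths. Choose $v\in T\setminus F$. In $G'$, the vertex $v$ has a neighbour in $\Lambda\setminus F$, from which $G'[\Lambda]-F$ has a path to $Q$. Replace each edge of this route by a path of $G$ with no internal vertex in $Z$. We obtain a walk from $T$ to $Q$ that avoids $F$ and $W\setminus T$, which is a contradiction.

Take these $|T|$ paths, each stopped at its first vertex in $Q$. Each meets $W$ only in its first vertex. Let $Q_0$ be the set of their ends in $Q$, and choose two neighbours in $H[Q]-Q_0$ for each vertex of $Q_0$, all distinct. The graph $H[Q]-Q_0$ is $\ell$-linked by Theorem~\ref{linked}. So, using the chosen neighbours, we can join the ends belonging to $\mathcal A_i$ in a chain, disjointly for all $i$. Adding these paths to the members of $\mathcal A_i$ gives a connected set. These sets form a $K_{t+1}$-model, which is a contradiction.
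\end{proof}

\section{Highly Connected Graphs}\label{High}

We now combine the preceding lemmas.

\begin{proof}[Proof of Theorem~\ref{connected}]
We need two more known results.
\begin{itemize}
\item There is an integer $a$ such that for every $\theta\geq1$, every $K_\theta$-minor-free graph is $a\theta$-choosable. This is the linear list Hadwiger theorem of OpenAI~\cite{OpenAI3}; see~\cite{GXshort} for a shorter proof.
\item Every $K_t$-minor-free graph with maximum degree at most $\Delta$ has a $3$-colouring with clustering bounded by a fixed polynomial in $\Delta t$; see Brada\v c, Fox, Steiner, Sudakov and Zhang~\cite[Lemma~5.1]{BFSSZ}. So there is an integer $\beta\geq4$ such that for large $t$, every $K_{t+1}$-minor-free graph with maximum degree at most $8t^5$ has a $3$-colouring with clustering $t^\beta$.
\end{itemize}

Assume that $\eps\leq\frac12$, and let $L$ be given by Lemma~\ref{halving} for $\eps/2$. Define
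\begin{gather*}
g:=\ceil{6(27a+26)/\eps},\qquad J:=\tbinom g2,\qquad q:=1/(80J^2),\\
k:=\ceil{12/q},\qquad K:=\ceil{4(L+g)/q},\qquad c:=\max\{k^2,kKg\}.
\end{gather*}
Note that $K\geq2g$. Choose $C$ so that Lemma~\ref{tame} applies with exponent $\beta+2$ and $\gamma=K$, both for $p=\frac12$ and for $p=q/8$. By the Kostochka--Thomason theorem, increasing $C$ makes the statement vacuous for any bounded range of $t$. So we may assume that $t$ is large. In particular, $K_{t+1}$-minor-free graphs have average degree at most $t^2$. Let
\[
\theta:=2\ceil{(t+1)/g}\qquad\text{and}\qquad\sigma:=3a\theta .
\]
Then $t/g\leq\theta\leq3t/g$ and $J\theta\leq2gt\leq Kt$.

Let $G$ be a $Ct$-connected $K_{t+1}$-minor-free graph. Call $S\subseteq V(G)$ \emph{rich} if a uniformly random subset of $S$ contains a $K_\theta$-model with probability at least $\frac12$. The first claim assembles a large complete minor from small ones, as in the work of Norin, Postle and Song~\cite{NPS}.

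\begin{CLAIM}\label{few}
No $Kt$-tame set contains $J$ disjoint $K_\theta$-models. Moreover, $G$ does not have $2J$ disjoint rich sets, each with at most $t^{\beta+1}$ vertices.
\end{CLAIM}

\begin{clproof}
Consider $J$ disjoint $K_\theta$-models. Split $\{1,\dots,t+1\}$ into $g$ groups of size at most $\theta/2$. Assign a different model to each pair of groups, and give each index in these two groups its own branch set of that model. Let $\mathcal A_i$ consist of the branch sets given to $i$. Any two indices share a model. So $\mathcal A_1,\dots,\mathcal A_{t+1}$ is a complete family in the touching graph of the $J\theta\leq Kt$ branch sets. This proves the first statement.

Given $2J$ rich sets as in the second statement, let $W$ be a uniformly random subset of their union. With probability at least $\frac12$, the set $W$ contains $J$ disjoint $K_\theta$-models. By Lemma~\ref{tame}, it is $Kt$-tame with probability at least $\frac9{10}$. This contradicts the first statement.
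\end{clproof}

\begin{CLAIM}\label{rich}
If $|S|\leq t^{\beta+1}$ and $G[S]$ is not $\sigma$-choosable, then $S$ is rich.
\end{CLAIM}

\begin{clproof}
If $S$ is not rich, then it has a partition $S_1,S_2$ such that neither part contains a $K_\theta$-model. Given lists of size $\sigma$, reserve each colour for $S_1$ or for $S_2$ independently and uniformly at random. By Chernoff's inequality and the union bound, with positive probability each vertex has at least $a\theta$ colours in its list that are reserved for its part. Both $G[S_1]$ and $G[S_2]$ are $a\theta$-choosable. So $G[S]$ is $\sigma$-choosable.
\end{clproof}

Let $Y$ be the union of a maximal family of disjoint rich sets, each with at most $t^\beta$ vertices. By Claim~\ref{few}, $|Y|\leq2Jt^\beta\leq t^{\beta+1}$. We colour $G-Y$ and $G[Y]$ separately. The next proof uses a variant of the counting argument in~\cite{EKKOS,OOW}, and a simple version of the levels used in~\cite{GX}.

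\begin{CLAIM}\label{outside}
$G-Y$ is properly $6(\sigma+4\theta)$-colourable.
\end{CLAIM}

\begin{clproof}
Let $H:=G-Y$ and $n:=|V(H)|$. Then $H$ has no rich set with at most $t^\beta$ vertices.

We first show that for each $B\subseteq V(H)$, at most $t^3|B|$ vertices of $H-B$ have at least $4\theta$ neighbours in $B$. Take these vertices in turn, and assign each to a pair of its neighbours in $B$ that has so far received fewer than $t$ vertices. If this is ever impossible, then there are $4\theta$ vertices in $B$ such that each pair of them has its own $t$ common neighbours. These vertices and neighbours form a set of size at most $t^4$. A random subset of it contains a subdivision of $K_\theta$ with probability $1-o(1)$, so the set is rich, which is a contradiction. Thus every vertex is assigned. The pairs that receive a vertex are the edges of a minor of $G$ with vertex set $B$. So there are at most $t^2|B|$ such pairs, and the bound follows.

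Let $V_0:=V(H)$, and initially let $V_i:=\emptyset$ for $i\geq1$. Repeatedly replace $V_{i+1}$, simultaneously for all $i\geq0$, by
\[
V_{i+2}\cup\big\{v\in V_i:\ |N(v)\cap V_i|>8t^5\ \text{ or }\ |N(v)\cap V_{i+2}|\geq4\theta\big\}.
\]
This operation is monotone, so the sets only grow. With $\rho:=1/(4t^3)$, it preserves the inequalities $|V_i|\leq\rho^in$, since the displayed set has size at most
\[
(1+t^3)|V_{i+2}|+|V_i|/(8t^3)\leq\rho^{i+1}n .
\]
So the process reaches a fixed point, at which $V_0\supseteq V_1\supseteq\cdots$ and $V_i=\emptyset$ for large $i$. Call $V_i\setminus V_{i+1}$ the $i$-th \emph{level}. Each of its vertices has at most $8t^5$ neighbours in $V_i$ and fewer than $4\theta$ neighbours in $V_{i+2}$.

Split each level into three classes whose components have at most $t^\beta$ vertices. These components are $\sigma$-choosable by Claim~\ref{rich}. Take six disjoint palettes of size $\sigma+4\theta$, and assign one to each component according to its class and the parity of its level. Colour the components in decreasing order of level. When we reach a component in level $i$, its coloured neighbours with the same palette lie in $V_{i+2}$. So each of its vertices has at least $\sigma$ available colours, and the colouring extends.
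\end{clproof}

Let $\mathcal R$ be the family of sets $R\subseteq Y$ such that $G[Y\setminus R]$ has a colouring with clustering $c$ and at most $(\frac12+\frac\eps2)t+2\theta$ colours.

\begin{CLAIM}\label{weighted}
For all weights $w$ on $Y$, some $R\in\mathcal R$ has $w(R)\leq q\,w(Y)$.
\end{CLAIM}

\begin{clproof}
If $w(Y)=0$, then take $R=Y$. Otherwise scale so that $w(Y)=Kt$. By Lemma~\ref{tame} with $p=q/8$ and Markov's inequality, there is a $Kt$-tame set $W\subseteq Y$ with $w(Y\setminus W)\leq qKt/4$. Put $Y\setminus W$ into $R$. We colour most of $W$ in three stages, using disjoint palettes.

First, let $B$ be the set of vertices in $W$ with weight greater than $1/k$. Then $|B|\leq kKt$. Colour $B$ with $\theta$ colours, using each at most $kKg$ times.

Second, let $\mathcal A$ be a maximal family of disjoint atoms in $G[W\setminus B]$. Then $|\mathcal A|\leq Kt$. Since $W$ is $Kt$-tame, Lemma~\ref{halving} applies to the touching graph of $\mathcal A$. So we may put at most $Lt$ atoms, with total weight at most $2Lt$, into $R$, and colour the other atoms with at most $(\frac12+\frac\eps2)t$ colours so that touching atoms receive distinct colours.

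Third, apply Lemma~\ref{atoms} to the graph induced by the rest of $W$. This graph contains no atom, so each part has weight less than $1$. Choose a maximal collection of disjoint $K_\theta$-models whose branch sets are parts, and put these parts into $R$. By Claim~\ref{few}, their total weight is at most $J\theta\leq2gt$. Since the partition is chordal, the other parts can be coloured with $\theta$ colours so that touching parts receive distinct colours.

Each coloured atom and each coloured part is thin. So moving further vertices with total weight at most $3Kt/k\leq qKt/4$ into $R$ breaks them all into components with at most $k^2$ vertices. Now $R\in\mathcal R$, and
\[
w(R)\leq qKt/2+2(L+g)t\leq qKt .
\]
\end{clproof}

Suppose that $\chi(G[R])>3\sigma$ for every $R\in\mathcal R$. By Claim~\ref{weighted} and Lemma~\ref{packing} with $n=2J$, the graph $G[Y]$ has $2J$ disjoint subgraphs with chromatic number greater than $\sigma$. Their vertex sets are rich by Claim~\ref{rich}, which contradicts Claim~\ref{few}. So $\chi(G[R])\leq3\sigma$ for some $R\in\mathcal R$.

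Colour $G-Y$, $G[R]$ and $G[Y\setminus R]$ with disjoint palettes. The resulting colouring has clustering $c$, and the number of colours is at most
\[
6(\sigma+4\theta)+3\sigma+2\theta+(\tfrac12+\tfrac\eps2)t=(27a+26)\theta+(\tfrac12+\tfrac\eps2)t\leq(\tfrac12+\eps)t .\qedhere
\]
\end{proof}

\section{Main Proof}\label{MainProof}

Taking a minimal set with small boundary is a standard way to find a highly connected part of a graph. We need a version in which the whole set lies in a highly connected minor.

\begin{LEM}\label{peel}
For each integer $k\geq1$, every non-empty graph $G$ has a non-empty vertex set $X$ with $|N(X)|\leq4k$, such that $|X|\leq4k$ or $G[X]$ is a spanning subgraph of a $k$-connected minor of $G$.
\end{LEM}

\begin{proof}
Let $X$ be a minimal non-empty set with $|N(X)|\leq4k$, which exists since $V(G)$ is a candidate. Assume that $|X|>4k$. Suppose that some $S\subseteq N(X)$ has fewer than $|S|$ neighbours in $X$. Removing these neighbours from $X$ leaves a smaller non-empty set with at most $4k$ neighbours, which is a contradiction. So by Hall's theorem, $N(X)$ can be matched into $X$. Contract this matching in $G[X\cup N(X)]$ to obtain a graph $G'$ with vertex set $X$ that contains $G[X]$.

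Suppose that $G'$ is not $k$-connected. Then $X$ has a partition $Z,X_1,X_2$ with $|Z|<k$, such that $X_1$ and $X_2$ are non-empty and do not touch in $G'$. We may assume that at most $2k$ vertices of $N(X)$ are matched into $X_1$. Each neighbour of $X_1$ in $G$ lies in $Z$ or is matched into $Z\cup X_1$. So $|N(X_1)|\leq4k$, which contradicts the minimality of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C$ and $c$ be given by Theorem~\ref{connected} for $\eps/2$. We may assume that $c\geq8C$. Let $d_0:=\ceil{8C/\eps}$ and $d:=d_0+c$.

We use induction on the number of vertices of a $K_{t+1}$-minor-free graph $G$, the empty graph being trivial. Let $X$ be given by Lemma~\ref{peel} with $k=Ct$. By induction, $G-X$ has a $\ceil{(\frac12+\eps)t}$-colouring with degeneracy $d$. At most $4Ct/d_0\leq\eps t/2$ colours appear more than $d_0$ times on $N(X)$. So there are at least $\ceil{(\frac12+\frac\eps2)t}$ other colours. Use them to colour $G[X]$ with clustering $c$. If $|X|\leq4Ct$, then it suffices to use these colours as evenly as possible. Otherwise, apply Theorem~\ref{connected} to the minor given by Lemma~\ref{peel}.

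Each vertex in $X$ has at most $d_0+c=d$ neighbours of its own colour in $G$. So every non-empty monochromatic subgraph has a vertex of degree at most $d$, whether or not it meets $X$.
\end{proof}

\section{Applications and Lower Bounds}\label{Applications}

\subsection{Colin de Verdi\`ere Parameter}
Ossona de Mendez, Oum and Wood~\cite{OOW} showed that graphs with Colin de Verdi\`ere parameter $\mu(G)\leq k$ are $k$-colourable with defect $2^{O(k\log\log k)}$. The conjecture that they are properly $(k+1)$-colourable is false~\cite{OpenAI2}. Such graphs have no $K_{k+2}$ minor, and they are forests when $k=1$. Since $\ceil{\frac23(k+1)}\leq k$ for $k\geq2$, Theorem~\ref{main} with $\eps=\frac16$ gives the following.

\begin{COR}
There is an integer $d$ such that for every $k\geq1$, every graph $G$ with $\mu(G)\leq k$ has a $k$-colouring with degeneracy $d$.
\end{COR}

\subsection{Vertex-Transitive Graphs}
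For these graphs, Theorem~\ref{connected} settles the conjecture of Gu and Xu.

\begin{COR}
For every $\eps>0$ there is an integer $d$ such that for every $t\geq1$, every vertex-transitive $K_{t+1}$-minor-free graph has a $\ceil{(\frac12+\eps)t}$-colouring with defect $d$.
\end{COR}

\begin{proof}
We may assume that the graph is connected, with degree $\Delta$. By a theorem of Watkins~\cite{Watkins}, its connectivity is at least $2\Delta/3$. Let $C$ be as in Theorem~\ref{connected}, which applies if $\Delta\geq2Ct$. Otherwise, following Lov\'asz~\cite{Lovasz}, take a colouring with the fewest monochromatic edges. Each vertex has a colour that appears least often among its neighbours, so the defect is at most $\Delta/(t/2)\leq4C$.
\end{proof}

\subsection{Lower Bounds}
For all $t\geq2$ and $d\geq1$, there is a graph with tree-depth $t$ that has no $(t-1)$-colouring with defect $d$; see~\cite{EKKOS,OOW}. It has treewidth at most $t-1$, so it is a subgraph of a $(t-1)$-tree, which is $(t-1)$-connected and $K_{t+1}$-minor-free. Hence for $\eps<\frac12$, degeneracy cannot be replaced by defect in Theorem~\ref{main}, and the connectivity in Theorem~\ref{connected} must be linear in $t$.

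These examples do not show that the factor $\frac12$ is needed in either theorem. We conclude with this question.

\begin{PROB}
Is it true that for every $\eps>0$ there exists $d$ such that every $K_{t+1}$-minor-free graph has an $\ceil{\eps t}$-colouring with degeneracy $d$?
\end{PROB}

\begin{thebibliography}{99}
\small

\bibitem{BFSSZ} D.~Brada\v c, J.~Fox, R.~Steiner, B.~Sudakov and S.~Zhang. Coloring small locally sparse degenerate graphs and related problems. arXiv:2601.15245, 2026.

\bibitem{CGGHK} K.~Censor-Hillel, M.~Ghaffari, G.~Giakkoupis, B.~Haeupler and F.~Kuhn. Tight bounds on vertex connectivity under sampling. \emph{ACM Trans. Algorithms} 13, 2017.

\bibitem{CS} M.~Chudnovsky and P.~Seymour. Packing seagulls. \emph{Combinatorica} 32, 2012.

\bibitem{DP} M.~Delcourt and L.~Postle. Reducing linear Hadwiger's conjecture to coloring small graphs. \emph{J. Amer. Math. Soc.} 38, 2025.

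\bibitem{DM} P.~Duchet and H.~Meyniel. On Hadwiger's number and the stability number. \emph{Ann. Discrete Math.} 13, 1982.

\bibitem{DEMW} V.~Dujmovi\'c, L.~Esperet, P.~Morin and D.~R.~Wood. Proof of the clustered Hadwiger conjecture. \emph{Proc. FOCS}, 2023.

\bibitem{EKKOS} K.~Edwards, D.~Y.~Kang, J.~Kim, S.~Oum and P.~Seymour. A relative of Hadwiger's conjecture. \emph{SIAM J. Discrete Math.} 29, 2015.

\bibitem{GXshort} Y.~Gu and R.~Xu. A shorter proof of the linear list Hadwiger conjecture. arXiv:2610.01946, 2026.

\bibitem{GX} Y.~Gu and R.~Xu. An asymptotically tight bound on the defect in the list version of Hadwiger's conjecture. arXiv:2612.39746, 2026.

\bibitem{Hadwiger} H.~Hadwiger. \"Uber eine Klassifikation der Streckenkomplexe. \emph{Vierteljschr. Naturforsch. Ges. Z\"urich} 88, 1943.

\bibitem{vdHW} J.~van den Heuvel and D.~R.~Wood. Improper colourings inspired by Hadwiger's conjecture. \emph{J. London Math. Soc.} 98, 2018.

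\bibitem{Kahn} J.~Kahn. A linear programming perspective on the Frankl--R\"odl--Pippenger theorem. \emph{Random Structures Algorithms} 8, 1996.

\bibitem{KR} N.~J.~Kalton and J.~W.~Roberts. Uniformly exhaustive submeasures and nearly additive set functions. \emph{Trans. Amer. Math. Soc.} 278, 1983.

\bibitem{Kostochka} A.~V.~Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica} 4, 1984.

\bibitem{KW} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{J. ACM} 67, 2020.

\bibitem{Lovasz} L.~Lov\'asz. On decomposition of graphs. \emph{Studia Sci. Math. Hungar.} 1, 1966.

\bibitem{Norin} S.~Norin. $3t-2$ colours suffice. arXiv:2612.26943, 2026.

\bibitem{NPS} S.~Norin, L.~Postle and Z.-X.~Song. Breaking the degeneracy barrier for coloring graphs with no $K_t$ minor. \emph{Adv. Math.} 422, 2023.

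\bibitem{OpenAI1} OpenAI. A counterexample to Hadwiger's conjecture. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{OpenAI2} OpenAI. A counterexample to the Colin de Verdi\`ere chromatic conjecture. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{OpenAI3} OpenAI. A linear list-coloring bound in terms of the Hadwiger number. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{OOW} P.~Ossona de Mendez, S.~Oum and D.~R.~Wood. Defective colouring of graphs excluding a subgraph or minor. \emph{Combinatorica} 39, 2019.

\bibitem{TW} R.~Thomas and P.~Wollan. An improved linear edge bound for graph linkages. \emph{European J. Combin.} 26, 2005.

\bibitem{Thomason} A.~Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.} 95, 1984.

\bibitem{Watkins} M.~E.~Watkins. Connectivity of transitive graphs. \emph{J. Combin. Theory} 8, 1970.

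\bibitem{Wood} D.~R.~Wood. Hadwiger's conjecture and chordal partitions. arXiv:2612.31855, 2026.

\end{thebibliography}
\end{document}
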